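# Time-uniform convergence of the bootstrap particle filter without strong mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unmodified bootstrap particle filter converges at the optimal rate $N^{-1/2}$, uniformly over an infinite time horizon, for a broad class of noncompact hidden Markov models. The class includes every stable scalar linear Gaussian model and the stochastic volatility model. We also show that geometric ergodicity alone is not sufficient, even with bounded likelihoods. This answers van Handel's tightness problem negatively. The main tool is a weighted form of the Kim–Mehta minimum variance duality, which shows that the exact filter inherits exponential forgetting from a geometrically ergodic signal.

## 1. The problem and the results

Let $(X_n)$ be a Markov chain with kernel $P$ and initial law $\mu$. Given $X$, the observations $Y_n$ are independent with laws $g(X_n,y)\varphi(dy)$. All spaces are standard Borel, $\varphi$ is $\sigma$-finite, $g>0$, and $g(\cdot,y)$ is bounded for each $y$. The predictor and the filter are
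$$\eta_n=\operatorname{Law}(X_n\mid Y_{0:n-1}),\qquad \pi_n=\operatorname{Law}(X_n\mid Y_{0:n}).$$

The bootstrap filter [1] starts from $\nu_0=\mu$. At time $n$ it draws $\xi_n^1,\dots,\xi_n^N$ independently from $\nu_n$. With $g_n=g(\cdot,Y_n)$, it sets
$$\eta_n^N=\frac1N\sum_i\delta_{\xi_n^i},\qquad \pi_n^N(f)=\frac{\eta_n^N(g_nf)}{\eta_n^N(g_n)},\qquad \nu_{n+1}=\pi_n^NP.$$
In simulations of ergodic models its error does not grow with $n$. The problem is to prove this on noncompact spaces.

### Previous results

- Del Moral–Guionnet and Del Moral–Miclo [2] proved time-uniform bounds of order $N^{-1/2}$ under strong mixing, that is, $P(x,\cdot)\ge\varepsilon P(x',\cdot)$ for all $x,x'$, or a multistep version. This typically requires a compact state space. The noncompact extensions in [3] modify the algorithm or require informative observations.
- Van Handel [4] proved convergence of *time averages*, without a rate, provided the particle system is tight. He left tightness under minimal ergodicity and observation assumptions as an open problem.
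- Whiteley [5] and Douc–Moulines–Olsson [6] obtained time-uniform control of the *asymptotic* variance, where $N\to\infty$ is taken first.
- Caffarel–Del Moral–de Montella [7] proved nonasymptotic time-uniform bounds for potentials satisfying uniform deterministic conditions. Gaussian likelihoods evaluated along an unbounded observation sequence violate these conditions.
- Del Moral–Gerber [8] bound the largest error up to time $T$ by $\sqrt{\log T/N}$, up to a logarithmic factor and with high probability. They allow unstable signals. As they note, for data generated by the model their condition on the observations holds only on finite horizons.

To my knowledge, the bound (1) below was unknown even for van Handel's motivating example $X_{n+1}=0.9X_n+\zeta_{n+1}$, $Y_n=X_n+\zeta_n'$, with standard Gaussian noises.

### Assumptions

Write $\|\cdot\|$ for the total variation norm, so probability measures are at distance at most $2$. A superscript $\nu$ or $x$ indicates the initial law $\nu$ or $\delta_x$. Let $p_\nu$ be the density of $Y_{0:n}$ under $\mathbb P^\nu$, and let $K_m(x,\cdot)$ be the law of $(Y_{0:m-1},X_m)$ under $\mathbb P^x$. Fix a finite measurable $V\ge1$ with $\mu(V)<\infty$.

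**(A1) Geometric ergodicity.** $PV\le\lambda V+b$ with $0<\lambda<1$. For each $r$ there is $m\ge1$ with
$$\inf_{V(x),V(x')\le r}\|P^m(x,\cdot)\wedge P^m(x',\cdot)\|>0.$$

**(A2) Nondegenerate observations.** For each $r$,
$$\inf_{V(x),V(x')\le r}\int g(x,y)\wedge g(x',y)\,\varphi(dy)>0.$$

**(A3) Local domination.** There are $m_0\ge1$ and $a\in(0,1)$ such that, for each $r\ge1$, a single measure of mass at most $Cr^a$ dominates all $K_{m_0}(x,\cdot)$ with $V(x)\le r$.

**(A4) The drift dominates selection.** There are $\theta>0$ and $\kappa\ge0$ with $\theta+\kappa<1$, and a measurable $A(y)\ge1$, such that $PV\le CV^\theta$, $\mathbb E^x\log A(Y_0)\le CV(x)$, and
$$g(x,y)\le A(y)V(x)^\kappa g(x',y)\quad\text{whenever }V(x')\le V(x).$$

### New results

**Theorem 1.** Assume (A1)–(A4) and let $1\le q<2/(1+a)$. Then for all $N$,
$$\sup_{n\ge0}\ \sup_{|f|\le1}\ \big(\mathbb E|\pi_n^Nf-\pi_nf|^q\big)^{1/q}\le CN^{-1/2}.\tag{1}$$

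The expectation is over the observations and the particles. By the central limit theorem, the rate is optimal already at $n=0$.

**Corollary 2.** Let $X_{n+1}=\Phi(X_n)+\sigma(X_n)\zeta_{n+1}$ in $\mathbb R^d$, with standard Gaussian noise and sub-Gaussian $\mu$. Suppose $|\Phi(x)|\le\rho|x|+C$ with $0\le\rho<1$, and $\sigma\sigma^{\mathsf T}$ is bounded and uniformly positive definite. Then (1) holds for every $q\in[1,2)$ in each of the following cases.

(a) $Y_n=h(X_n)+\zeta_n'$ with standard Gaussian noise, where $h$ is locally bounded and $|h(x)|=c_0|x|+o(|x|)$ for some $c_0\ge0$. This includes all bounded $h$, and $h(x)=c_0x$.

(b) $Y_n=h(X_n)+\zeta_n'$, where $|h(x)|\le C(1+|x|)$ and the noise has a Lipschitz log-density, such as Laplace or Student noise.

(c) The stationary stochastic volatility model: $d=1$, $\Phi(x)=\rho x$, $\sigma$ is constant, and $Y_n=e^{X_n/2}\zeta_n'$ with standard Gaussian noise.

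The stronger drift condition in (A4) cannot be dropped.

**Theorem 3.** There is a model on a countable state space satisfying (A1)–(A3), with binary observations and $1/200\le g\le1$, such that for every $N\ge2$ all particles almost surely escape to infinity. For one state $o$,
$$\lim_{n\to\infty}\mathbb E|\pi_n^N(o)-\pi_n(o)|=40/41\qquad\text{for every }N\ge2.$$

This example satisfies the hypotheses called "Case I" in §4.1 of the arXiv version of [4]. Those hypotheses therefore do not imply tightness, contrary to what is stated there. Divergence for *unstable* signals was shown in [7].

Restarting the algorithm removes the need for (A4).

**Theorem 4.** Assume (A1)–(A3), let $N\ge2$, and put $\ell=\lceil\log^2N\rceil$. At each multiple $s$ of $\ell$, start a bootstrap filter from $\mu P^s$ and run it for $2\ell$ steps. Always report the oldest running filter. This estimator satisfies (1) for $1\le q<2/(1+a)$.

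This uses $3N$ particles, including $N$ unweighted copies of the signal that supply the initial samples. It covers every stable multivariate linear Gaussian model with nondegenerate noises.

The positive results rest on the following theorem about the exact filter.

**Theorem 5.** Under (A1) and (A2) alone, there are $C,c>0$ such that, whenever $\nu(V)+\nu'(V)<\infty$,
$$\int\|\pi_n^\nu-\pi_n^{\nu'}\|\,(p_\nu\wedge p_{\nu'})\,d\varphi^{\otimes(n+1)}\le Ce^{-cn}\big(\nu(V)+\nu'(V)\big).\tag{2}$$
Moreover, $\limsup_n n^{-1}\log\|\pi_n^\nu-\pi_n^{\nu'}\|\le-c$ holds $\mathbb P^\nu$-almost surely.

At this generality, forgetting was known without a rate [9]. The exponential estimates I know of need further hypotheses, such as two-sided local density bounds or global Dobrushin conditions [10].

### Method and scope

Kim and Mehta [11] solve an observation-adapted backward equation from an observation-dependent terminal function. They express the terminal variance as the initial variance plus a running cost. The link between decay of this variance and filter stability is due to them [12], and Mehta [13] treats finite models in discrete time.

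We insert the weight $1+\varepsilon V$ of Hairer–Mattingly [14] into their identity and obtain a contraction. This controls the particle error over logarithmic horizons. A splitting argument in the manner of Nummelin [15] then extends the bound to all times.

The results concern well-specified models, bounded test functions and $q<2$. Constants $C,c$ may change from line to line. They never depend on $n$, $N$, or the arbitrary priors $\nu,\nu',\eta$. Densities of kernels are chosen jointly measurable, and $\eta(f;S)$ means $\eta(f1_S)$.

## 2. Duality and exponential forgetting

Choose $B\ge1$ such that $P^kV\le\lambda V+B$ for all $k\ge1$. For each $r$ there are $m$ and $\alpha>0$ with
$$\|K_m(x,\cdot)\wedge K_m(x',\cdot)\|\ge\alpha\qquad\text{if }V(x),V(x')\le r.\tag{3}$$
To see this, use (A1) to couple two signal paths so that their endpoints agree with probability at least some $\alpha_0>0$. By Markov's inequality, both paths stay in a fixed sublevel set of $V$ except with probability $\alpha_0/2$. Given the paths, couple the $m$ observations one at a time using (A2).

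Set $R=20B/(1-\lambda)$, take $m,\alpha$ from (3) with $r=R$, and put
$$K=K_m,\qquad \varepsilon=\min\Big\{\frac1R,\frac{\alpha}{9B}\Big\},\qquad \delta=\varepsilon B,\qquad W=1+\varepsilon V.$$
Define $\chi(\eta)=1-\delta$ if $\eta(V)\le R/2$, and $\chi(\eta)=1+\delta$ otherwise.

**Lemma 6.** Let $\eta(V)<\infty$, let $v(y_{0:m-1},x_m)$ be bounded, and let $u=Kv$. If $\eta(u)=0$, then
$$\eta(u^2/W)\le\chi(\eta)\,\eta K(v^2/W),$$
where $W$ on the right is evaluated at $x_m$.

*Proof.* Put $\bar W=KW$, $t=u/\bar W$, $\omega(dx)=\bar W(x)\eta(dx)$, and
$$e(x)=\int W\,\big(v/W-t(x)\big)^2\,dK(x,\cdot).$$
Expanding the square gives the weighted duality identity
$$\eta K(v^2/W)=\omega(t^2)+\eta(e).\tag{4}$$
For $W\equiv1$, the term $\eta(e)$ is the discrete counterpart of the running cost in [11].

Let $S=\{V\le R\}$, $I=\omega(t^2;S)$ and $O=\omega(t^2;S^c)$. We have
$$\frac{\bar W}{W}\le1+\varepsilon\,\frac{B-(1-\lambda)V}{1+\varepsilon V}.$$
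The right side decreases in $V$. It is at most $1+\delta$ everywhere and at most $1-9\delta$ off $S$. Hence
$$\eta(u^2/W)=\omega(t^2\bar W/W)\le(1+\delta)I+(1-9\delta)O.\tag{5}$$
With (4), this settles the case $\eta(V)>R/2$.

Now suppose $\eta(V)\le R/2$. Then $\omega(S)\ge1/2$, $\omega(1)\le2$, and $\bar W\le2$ on $S$. Since $W\ge1$, (3) gives
$$e(x)+e(x')\ge\frac\alpha2\big(t(x)-t(x')\big)^2\qquad(x,x'\in S).$$
Also $\omega(t)=\eta(u)=0$, so $\omega(t;S)^2=\omega(t;S^c)^2\le2O$. Therefore
$$I=\frac{\omega(t;S)^2}{\omega(S)}+\frac1{2\omega(S)}\iint_{S^2}\big(t(x)-t(x')\big)^2\,d\omega\,d\omega\le4O+\frac4\alpha\eta(e).$$
Write $(1+\delta)I=(1-\delta)I+2\delta I$ in (5). This gives
$$\eta(u^2/W)\le(1-\delta)(I+O)+\frac{8\delta}\alpha\eta(e).$$
Since $8\delta/\alpha\le8/9\le1-\delta$, the claim follows from (4). ∎

**Proof of Theorem 5.** Let $\bar\nu=(\nu+\nu')/2$, and work under $\mathbb P^{\bar\nu}$ with predictors $\eta_k$. Let $F=F(X_n,Y_{0:n})$ satisfy $|F|\le1$ and $\mathbb E^{\bar\nu}[F\mid Y_{0:n}]=0$. Solve the dual backward equation
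$$u_n(x;y_{0:n-1})=\int F(x,y_{0:n})g(x,y_n)\varphi(dy_n),$$
$$u_k(x;y_{0:k-1})=\iint u_{k+1}(x';y_{0:k})\,g(x,y_k)\varphi(dy_k)P(x,dx').$$
Then $u_k(X_k)=\mathbb E[F\mid X_{0:k},Y_{0:k-1}]$. In particular, $|u_k|\le1$ and $\eta_k(u_k)=0$ almost surely.

Put $D_j=\eta_{jm}(u_{jm}^2/W)\le1$. Lemma 6 gives
$$D_j\le\chi(\eta_{jm})\,\mathbb E[D_{j+1}\mid Y_{0:jm-1}].$$
Thus $D_0\le\mathbb E\prod_{j<k}\chi(\eta_{jm})$ for $k=\lfloor n/m\rfloor$.

To bound this product, let $G_j=1+\varepsilon\eta_{jm}(V)/2$. By the drift inequality, $\mathbb E[G_{j+1}\mid Y_{0:jm-1}]/G_j$ is always at most $1+\delta/2$. It is at most $1-2\delta$ when $\eta_{jm}(V)>R/2$. In both cases,
$$\chi(\eta_{jm})\,\mathbb E[G_{j+1}\mid Y_{0:jm-1}]\le(1-\delta/2)G_j.$$
As $G_k\ge1$, we get $D_0\le(1-\delta/2)^kG_0$. By Cauchy–Schwarz,
$$\bar\nu(|u_0|)\le\big(D_0\,\bar\nu(W)\big)^{1/2}\le Ce^{-cn}\bar\nu(V).\tag{6}$$

Choose $f(x,y_{0:n})$ with $|f|\le1$ and $(\pi_n^\nu-\pi_n^{\nu'})f=\|\pi_n^\nu-\pi_n^{\nu'}\|$. Take $F=(f-\pi_n^{\bar\nu}f)/2$. Since $\pi_n^{\bar\nu}=(p_\nu\pi_n^\nu+p_{\nu'}\pi_n^{\nu'})/(p_\nu+p_{\nu'})$,
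$$\nu(u_0)=\mathbb E^\nu F=\frac12\int\frac{p_\nu p_{\nu'}}{p_\nu+p_{\nu'}}\|\pi_n^\nu-\pi_n^{\nu'}\|\,d\varphi^{\otimes(n+1)}.$$
The fraction is at least $(p_\nu\wedge p_{\nu'})/2$, and $\nu\le2\bar\nu$. So (6) proves (2).

Harris' theorem [14] gives $\|\nu P^n-\nu'P^n\|\to0$. Hence the two signals can be coupled to agree eventually [16]. Since $g>0$, the two laws of the entire observation sequence are equivalent, so $p_{\nu'}/p_\nu$ has a positive limit $\mathbb P^\nu$-almost surely. For $c'<c$, (2) shows that
$$\sum_ne^{c'n}\|\pi_n^\nu-\pi_n^{\nu'}\|\,(1\wedge p_{\nu'}/p_\nu)<\infty\qquad\mathbb P^\nu\text{-a.s.}$$
This proves the last assertion. ∎

## 3. The particle error over short horizons

Assume (A1)–(A3) in this section and the next.

**Lemma 7.** Let $\eta(V)<\infty$ and $1\le q<2/(1+a)$. Put
$$L(x)=\frac{p_x(Y_{0:n})}{p_\eta(Y_{0:n})},\qquad \Delta(x)=\|\pi_n^x-\pi_n^\eta\|.$$
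Then
$$\mathbb E^\eta\big[\eta(L^2)^{q/2}\big]\le C\eta(V),\qquad \mathbb E^\eta\big[\eta(L^2\Delta^2)^{q/2}\big]\le Ce^{-cn}\eta(V).$$

*Proof.* The law of $Y_{0:n}$ is obtained from $K_{m_0}(x,\cdot)$ through a Markov kernel that does not depend on $x$. So (A3) gives a function $\Lambda_r(y_{0:n})$, of integral at most $Cr^a$, such that $p_x\le\Lambda_r$ almost everywhere whenever $V(x)\le r$.

Set $T_r=1\vee(\Lambda_r/p_\eta)$. Then $\mathbb E^\eta T_r\le Cr^a$. By Fubini, almost surely $L\le T_r$ holds $\eta$-almost everywhere on $\{V\le r\}$.

Let $S_j=\{2^j\le V<2^{j+1}\}$ and $w_j=\eta(L;S_j)$. Then $0\le w_j\le1$ and $\mathbb E^\eta w_j=\eta(S_j)\le2^{-j}\eta(V)$. Also $\eta(L^2;S_j)\le T_{2^{j+1}}w_j$. Since $q/(2-q)\ge1$, Hölder's inequality gives
$$\mathbb E^\eta\big[\eta(L^2;S_j)^{q/2}\big]\le(\mathbb E^\eta T_{2^{j+1}})^{q/2}(\mathbb E^\eta w_j)^{1-q/2}\le C2^{-\gamma j}\eta(V),$$
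where $\gamma=1-(1+a)q/2>0$. Subadditivity of $t^{q/2}$ yields
$$\mathbb E^\eta\big[\eta(L^2;V\ge2^J)^{q/2}\big]\le C2^{-\gamma J}\eta(V).\tag{7}$$
The case $J=0$ is the first claim.

For the second, put $T=T_{2^J}$, $Z=\eta(L^2\Delta^2;V<2^J)$ and $D=\eta((L\wedge1)\Delta)$. Apply (2) to $\delta_x$ and $\eta$, and integrate against $\eta(dx)$. This gives $\mathbb E^\eta D\le Ce^{-cn}\eta(V)$.

We have both $Z\le4T$ and $Z\le2T^2D$. Take their geometric mean, with weight $(2-q)/(2q)$ on the second. With $\beta=(2-q)/4$, this gives $Z^{q/2}\le4T^{1-\beta}D^\beta$. By Hölder,
$$\mathbb E^\eta Z^{q/2}\le C2^{aJ}e^{-c\beta n}\eta(V).$$
Combine this with (7) and $\Delta\le2$, taking $J=\lfloor c'n\rfloor$ for a small $c'>0$. ∎

From now on, fix $1\le q<q'<2/(1+a)$.

**Proposition 8.** If the signal and the particle filter both start from $\nu$, then for $|f|\le1$,
$$\mathbb E^\nu|\pi_n^Nf-\pi_n^\nu f|^q\le C\nu(V)\big(N^{-q/2}+(n+1)^2N^{-q'/2}\big).$$

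*Proof.* We stop the standard Feynman–Kac martingale [17]. Drop the superscript $\nu$, and write $\mathbb E_Y,\mathbb P_Y$ for conditioning on the observations. Let $\pi_{k,j}^x$ be the filter at time $j$ started from $\delta_x$ at time $k$. Put
$$L_{k,j}(x)=\frac{p_x(Y_{k:j})}{p_{\eta_k}(Y_{k:j})},\qquad \Delta_{k,j}(x)=\|\pi_{k,j}^x-\pi_j\|,\qquad R_k=\prod_{i<k}\frac{\eta_i^N(g_i)}{\eta_i(g_i)}.$$
Then
$$R_{k+1}\nu_{k+1}(h)=R_k\,\eta_k^N(g_kPh)/\eta_k(g_k).\tag{8}$$
By induction, $\mathbb E_Y[R_k\nu_k(h)]=\eta_k(h)$.

Fix $j$ and a bounded $\psi$, and set $h_k(x)=L_{k,j}(x)\pi_{k,j}^x\psi$. These functions satisfy $h_k=g_kPh_{k+1}/\eta_k(g_k)$ for $k<j$. By (8), $M_k=R_k\eta_k^N(h_k)$ is a martingale from $M_{-1}=\pi_j\psi$ to $M_j=R_{j+1}\pi_j^N\psi$. Its $k$th increment has conditional variance at most $R_k^2\nu_k(h_k^2)/N$.

Let $\tau=\min\{k:|R_k-1|>1/2\}$. The event $\{\tau>k\}$ is determined before generation $k$ is sampled, and on it $R_k^2\le\frac32R_k$. Summing the increments multiplied by $1_{\tau>k}$ gives
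$$\mathbb E_Y\big[1_{\tau>j}(R_{j+1}\pi_j^N\psi-\pi_j\psi)^2\big]\le\frac3{2N}\sum_{k\le j}\eta_k(h_k^2).$$
Taking first $\psi=1$, and then $j=n$ and $\psi=f-\pi_nf$, we obtain
$$\mathbb P_Y(\tau\le n+1)\le\frac6N\sum_{k\le j\le n}\eta_k(L_{k,j}^2),$$
$$\mathbb E_Y\big[1_{\tau>n+1}|\pi_n^Nf-\pi_nf|^2\big]\le\frac6N\sum_{k\le n}\eta_k(L_{k,n}^2\Delta_{k,n}^2).$$
By Jensen's inequality, subadditivity and $1\wedge t\le t^{q'/2}$,
$$\mathbb E_Y|\pi_n^Nf-\pi_nf|^q\le\frac C{N^{q/2}}\sum_{k\le n}\eta_k(L_{k,n}^2\Delta_{k,n}^2)^{q/2}+\frac C{N^{q'/2}}\sum_{k\le j\le n}\eta_k(L_{k,j}^2)^{q'/2}.$$
Given $Y_{0:k-1}$, the later observations follow $\mathbb P^{\eta_k}$, and $\mathbb E\eta_k(V)\le\nu(V)+B$. Apply Lemma 7 to each term. The first sum becomes a convergent geometric series, and the second has at most $(n+1)^2$ terms. ∎

## 4. From short horizons to all times

Let $\mathcal F_n=\sigma(X_{0:n},Y_{0:n-1},\xi_{0:n-1})$. We need only the following recurrence property, which is verified in Section 5.

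**(R)** There are $\mathcal F_n$-measurable $H_n\ge0$ with
$$\mathbb EH_0\le C,\qquad \mathbb E[H_{n+1}\mid\mathcal F_n]\le\lambda_1H_n+C,\qquad V(X_n)+\nu_n(V)\le\Psi(H_n).$$
Here $C$, $\lambda_1\in(0,1)$ and the finite nondecreasing function $\Psi$ do not depend on $N$.

**Proposition 9.** Assumptions (A1)–(A3) and (R) imply (1).

The obstacle is that at time $s$ the particles are drawn from $\nu_s$, whereas the data follow $\eta_s$. We construct a random time after which the data can be treated as coming from $\nu_s$.

*Proof.* Choose $B_1>0$ with $\mathbb E[H_{s+k}\mid\mathcal F_s]\le\lambda_1H_s+B_1$ for all $k\ge1$. Call $s$ *good* if $H_s\le r_0:=2B_1/(1-\lambda_1)$. Put $r_1=\Psi(r_0)$, and take $m,\alpha$ from (3) with $r=2r_1$.

At a good time, $V(X_s)\le r_1$ and $\nu_s(V\le2r_1)\ge1/2$. By concavity of the minimum, the measure
$$Q_s=K_m(X_s,\cdot)\wedge\nu_sK_m$$
then has mass at least $\alpha':=\alpha/2$.

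We may assume $N\ge2$. Let $J=\lceil C_*\log N\rceil$, with $C_*$ to be chosen. For $n<2Jm$, the bound follows from Proposition 8, because $J^2N^{-q'/2}\le CN^{-q/2}$. For larger $n$, put $s_j=n-2Jm+jm$.

*Step 1: splitting.* For each $j<J$ such that $s=s_j$ is good, toss a coin at time $s+m$ with success probability
$$\frac{dQ_s}{dK_m(X_s,\cdot)}(Y_{s:s+m-1},X_{s+m}).$$
The coins use independent auxiliary randomness and do not affect the system. Add each coin to the filtration when it is tossed. Let $\tau$ be the first $s_j$ whose coin succeeds, or $\infty$ if none does.

Given $\mathcal F_s$, the law of $(Y_{s:s+m-1},X_{s+m})$ restricted to success is $Q_s\le\nu_sK_m$. Given the observations, the particles from time $s$ onward depend on the past only through $\nu_s$. Hence, for $s=s_j$ and every measurable $\Xi\ge0$,
$$\mathbb E[1_{\tau=s}\,\Xi(Y_{s:n},\xi_{s:n})\mid\mathcal F_s]\le1_{\{\tau\ge s,\ s\text{ good}\}}\,\mathbb E^{\nu_s}\Xi(Y_{0:n-s},\xi_{0:n-s}).\tag{9}$$
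On the right, both the signal and the particles start from $\nu_s$. Each attempt succeeds with conditional probability at least $\alpha'$, so
$$\sum_{j<J}\mathbb P(\tau\ge s_j,\ s_j\text{ good})\le1/\alpha'.\tag{10}$$

*Step 2: success is likely.* Let $\varepsilon_1=\alpha'/(2B_1)$ and $U_j=1_{\tau\ge s_j}(1+\varepsilon_1H_{s_j})$. On $\{\tau\ge s_j\}$,
$$\mathbb E[U_{j+1}\mid\mathcal F_{s_j}]\le\begin{cases}1-\alpha'/2+\varepsilon_1\lambda_1H_{s_j},&H_{s_j}\le r_0,\\ 1+\varepsilon_1\frac{1+\lambda_1}2H_{s_j},&H_{s_j}>r_0.\end{cases}$$
Both expressions are at most $(1-c)U_j$. Since $\sup_s\mathbb EH_s\le C$, it follows that $\mathbb P(\tau=\infty)\le\mathbb EU_J\le Ce^{-cJ}$.

*Step 3: the sampling error.* Let $\tilde\pi_{s,n}$ be the exact filter at time $n$ started from $\nu_s$ at time $s$. By (9), (10) and Proposition 8,
$$\sum_{j<J}\mathbb E\big[1_{\tau=s_j}|\pi_n^Nf-\tilde\pi_{s_j,n}f|^q\big]\le CN^{-q/2}.$$

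*Step 4: the initialization error.* Fix $s=s_j$ with $j<J$, and let $\mathcal H_s=\sigma(Y_{0:s-1},\xi_{0:s-1})$. Consider the sub-probability measure
$$\mathbb P(\tau=s,\ Y_{s:n}\in\cdot\mid\mathcal H_s).$$
Its density is at most $p_{\eta_s}$, which is the conditional density of $Y_{s:n}$. By (9), it is also at most $1_{\{\nu_s(V)\le r_1\}}p_{\nu_s}$. Thus (2) applies and gives
$$\mathbb E\big[1_{\tau=s}\|\tilde\pi_{s,n}-\pi_n\|^q\big]\le Ce^{-c(n-s)}\big(r_1+\mathbb E\eta_s(V)\big).$$
Since $n-s_j\ge Jm$, the sum of these terms is at most $Ce^{-cJ}$.

Steps 2–4 give $\mathbb E|\pi_n^Nf-\pi_nf|^q\le CN^{-q/2}+Ce^{-cJ}$, with $c$ independent of $C_*$. Take $C_*=1/c$. ∎

**Proof of Theorem 4.** For $n<2\ell$, use Proposition 8. Otherwise the reported filter started at a time $s$ with $\ell\le n-s<2\ell$. The observations $Y_{s:n}$ have marginal law $\mathbb P^{\mu_s}$, where $\mu_s=\mu P^s$. By Proposition 8, the estimate is within $CN^{-1/2}$ in $L^q$ of $\tilde\pi f$, where $\tilde\pi$ is the exact filter started from $\mu_s$ at time $s$.

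Put $Z=(p_{\eta_s}/p_{\mu_s})(Y_{s:n})$ and $L(x)=p_x/p_{\mu_s}$. Since $\mathbb E\eta_s=\mu_s$, Jensen's inequality and Lemma 7 give
$$\mathbb EZ^{q'-1}=\mathbb E\int\eta_s(L)^{q'}p_{\mu_s}\le\int\mu_s(L^{q'})\,p_{\mu_s}\le\int\mu_s(L^2)^{q'/2}p_{\mu_s}\le C.$$
For $t\ge1$, split according to whether $Z\le t$ and apply (2):
$$\mathbb E\|\tilde\pi-\pi_n\|^q\le Cte^{-c\ell}+Ct^{1-q'}.$$
With $t=e^{c\ell/2}$, the right side is $O(N^{-1})$. ∎

## 5. Verifying the hypotheses

**Proof of Theorem 1.** We show that (A4) implies (R). Write $\eta=\eta_n^N$. At least half of its mass lies on $\{V\le2\eta(V)\}$. Integrating the likelihood inequality in (A4) over $x'$ in this set gives
$$g_n(x)\le2A(Y_n)V(x)^\kappa\eta(g_n)\qquad\text{if }V(x)>2\eta(V).$$
Hence
$$\pi_n^N(V^{1-\kappa})\le(2\eta(V))^{1-\kappa}+2A(Y_n)\eta(V)\le4A(Y_n)\eta(V).$$
With $\theta'=\theta/(1-\kappa)<1$, Jensen's inequality gives
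$$\nu_{n+1}(V)\le C\pi_n^N(V^\theta)\le C\big(A(Y_n)\eta_n^N(V)\big)^{\theta'}.$$
Take logarithms and use $\mathbb E[\eta_n^N(V)\mid\mathcal F_n]=\nu_n(V)$ to get
$$\mathbb E[\log\nu_{n+1}(V)\mid\mathcal F_n]\le\theta'\log\nu_n(V)+CV(X_n).$$
By (A1), $H_n=\log\nu_n(V)+C_1V(X_n)$ satisfies (R) when $C_1$ is large. Apply Proposition 9. ∎

**Proof of Corollary 2.** Fix $\theta\in(\rho^2,1)$ and let $V(x)=e^{\delta|x|^2}$, where $\delta>0$ is now a new small constant. Since
$$|\Phi(x)+\sigma(x)\zeta|^2\le\theta|x|^2+C(1+|\zeta|^2),$$
we have $PV\le CV^\theta$. This implies the drift inequality in (A1).

For $|x|\le s$, the transition and observation densities are uniformly bounded below on a fixed ball. This gives the overlap conditions in (A1) and (A2). In all three cases, the supremum over $|x|\le s$ of each density has integral at most $Ce^{Cs}$. The set $\{V\le r\}$ is the ball of radius $s=\sqrt{\delta^{-1}\log r}$, so (A3) holds for every $a\in(0,1)$. The same argument, in a Euclidean norm adapted to the dynamics, verifies (A1)–(A3) for all stable linear Gaussian models with nondegenerate noises.

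Now let $|x'|\le|x|$ and fix $\kappa\in(0,1-\theta)$. In case (a),
$$\log\frac{g(x,y)}{g(x',y)}=\frac{|h(x')|^2-|h(x)|^2}2+y\cdot\big(h(x)-h(x')\big)\le\kappa\delta|x|^2+C(1+|y|^2).$$
In case (b), this logarithm is at most $C(1+|x|)\le\kappa\delta|x|^2+C'$. So (A4) holds in both cases.

For (c) we verify (R) directly, discarding the null observation $y=0$. We use the following bound, valid in every model for $\psi\ge0$:
$$\mathbb E[\pi_n^N\psi\mid\mathcal F_n,Y_n]\le\int\frac{\psi(x)}{\nu_n\big(1\wedge(g_n/g_n(x))\big)}\,\nu_n(dx).\tag{11}$$
To prove it, condition on $\xi_n^1=x$. The variables $U_i=1\wedge(g_n(\xi_n^i)/g_n(x))$, $i\ge2$, are independent, and their mean $p$ is the denominator in (11). By convexity of $u\mapsto t^u$, the expected weight of the first particle is at most
$$\mathbb E\frac1{1+\sum_{i\ge2}U_i}=\int_0^1\mathbb E\,t^{\sum_{i\ge2}U_i}\,dt\le\int_0^1(1-p+pt)^{N-1}dt\le\frac1{Np}.$$
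Exchangeability now gives (11).

Here $g(x,y)\propto\exp(-x/2-y^2e^{-x}/2)$. Therefore
$$\frac{g(x',y)}{g(x,y)}\ge e^{-(x'-x)/2}\quad(x\le x'),\qquad \frac{g(x',y)}{g(x,y)}\ge e^{-(x'+y^2)/2}\quad(x,x'\ge0).\tag{12}$$
Let $x_\pm$ be the positive and negative parts of $x$, and put $V_\pm=e^{\delta x_\pm^2}$. For small $\delta$, we have $P(V_\pm e^{x_\pm/2})\le CV_\pm^\theta$. Set $\pi_{-1}^N=\mu$, so that $\nu_n=\pi_{n-1}^NP$ for all $n\ge0$. Write $z_\pm=\log\pi_{n-1}^N(V_\pm)$.

*Left tail.* The interval on which both $V_-\le4\nu_n(V_-)$ and $V_+\le4\nu_n(V_+)$ has $\nu_n$-mass at least $1/2$. Its right endpoint is at most $C\sqrt{1+z_+}$. Apply (11) and the first bound in (12) to the points left of this interval:
$$\mathbb E[\pi_n^NV_-\mid\mathcal F_n,Y_n]\le4\nu_n(V_-)+2e^{C\sqrt{1+z_+}}\nu_n(V_-e^{x_-/2})\le Ce^{\theta z_-+C\sqrt{1+z_+}}.$$

*Right tail.* Put $s_\pm=\sqrt{(z_\pm+\log4)/\delta}$. The interval $[-s_-,s_+]$ has $\pi_{n-1}^N$-mass at least $1/2$. From any $x$ in it, the chain enters $[\rho x_+,\rho x_++1]\subset[0,s_++1]$ with probability at least $ce^{-Cz_-}$. Apply (11) and the second bound in (12) to the positive points:
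$$\mathbb E[\pi_n^NV_+\mid\mathcal F_n,Y_n]\le C\exp\big(\theta z_++Cz_-+C\sqrt{1+z_+}+Y_n^2/2\big).$$

Let $z_\pm'=\log\pi_n^N(V_\pm)$ and $0<\epsilon\le1$. Jensen's inequality and $\mathbb E[Y_n^2\mid\mathcal F_n]=e^{X_n}\le CV(X_n)$ give
$$\mathbb E[z_-'+\epsilon z_+'\mid\mathcal F_n]\le(\theta+C\epsilon)z_-+\theta\epsilon z_++C\sqrt{1+z_+}+CV(X_n).$$
Choose $\epsilon$ with $\theta+C\epsilon<1$, and bound the square-root term by $(1-\theta)\epsilon z_+/2+C'$. Also $\nu_n(V)\le C(e^{z_-}+e^{z_+})$. Thus $H_n=z_-+\epsilon z_++C_1V(X_n)$ satisfies (R) for large $C_1$, and Proposition 9 applies. ∎

## 6. The counterexample

**Proof of Theorem 3.** The states are $o$ and the pairs $(k,\pm)$ with $k\ge1$. Call $k$ the *height* and $\pm$ the *sign*. The state $o$ has height $0$ and sign $+$.

- From $o$, move to $(1,+)$ with probability $1/200$, and otherwise stay.
- From height $k\ge1$, move to $(k+1,+)$ with probability $2/5$ and to $(k-1,-)$ with probability $3/5$. Here $(0,-)$ means $o$.
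- The observation is the sign of the state, flipped with probability $1/200$.

Take $V=1.2^{\text{height}}$. Then $PV=0.98V$ away from $o$. The set $\{V\le r\}$ has $O(1+\log r)$ points, and $P^m(x,o)>0$ once $m$ is at least the height of $x$. So (A1)–(A3) hold.

An excursion from $o$ has mean length $5$, so $o$ has stationary mass $1/(1+5/200)=40/41$. Let $\mu$ be the stationary law. Almost surely, the limiting frequency of the observation $-$ is at most $1/41+1/200<1/20$. Fix such an observation sequence and fix $N\ge2$.

*Selection reverses the drift.* Put $Z_n=\pi_n^N(1/V)$, and suppose all particles at time $n$ have height at least $2$. The new weights depend only on the new steps, which are independent of the choices of parents. Hence
$$\mathbb E_Y[Z_{n+1}\mid\xi_{0:n}]=\Gamma(Y_{n+1})Z_n,\qquad \Gamma(y)=1.2\,w(y)+\frac{1-w(y)}{1.2},$$
where $w(y)$ is the expected total weight of the particles that step down.

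Clearly $\Gamma(-)\le1.2$. Let $U\sim\operatorname{Bin}(N,2/5)$ count the upward steps. Then
$$w(+)=\mathbb E\frac{N-U}{199U+N-U}\le\mathbb P(U=0)+\frac{2N}{199}\,\mathbb E\frac1{U+1}\le\frac9{25}+\frac5{199}<\frac25.$$
Thus $\Gamma(+)\le0.98$. Since $1.2\cdot0.98^{19}<1$, the products $\Pi_n=\prod_{j\le n}\Gamma(Y_j)$ tend to $0$. In particular, infinitely many $s$ satisfy $\Pi_n\le\Pi_s$ for all $n\ge s$.

*Escape.* Each particle has weight at least $1/(199N)$. So $Z_n\ge z:=1/(240N)$ whenever some particle has height at most $1$. Choose $M\ge2$ with $1.2^{-M}\le z/2$, and let $s\ge M$ be one of the times just found.

Whatever the configuration at time $s-M$, all particles step up in each of the next $M$ generations with probability at least $200^{-NM}$. On this event, all heights at time $s$ are at least $M$, and $Z_s\le z/2$.

Let $T$ be the first time after $s$ at which some particle has height at most $1$. Then
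$$Z_{n\wedge T}\,\Pi_s/\Pi_{n\wedge T},\qquad n\ge s,$$
is a nonnegative martingale that dominates $Z_{n\wedge T}$. By the maximal inequality, $T=\infty$ with conditional probability at least $1/2$. On $\{T=\infty\}$ the martingale converges while $\Pi_n\to0$, so $Z_n\to0$.

Consequently, for infinitely many $s$,
$$\mathbb P_Y(Z_n\to0\mid\xi_{0:s-M})\ge\tfrac12\,200^{-NM}.$$
Lévy's zero–one law gives $Z_n\to0$ almost surely. Since the weights are bounded below, the minimum particle height tends to infinity. So $\pi_n^N(o)=0$ eventually, while $\mathbb E\pi_n(o)=40/41$ for every $n$. Bounded convergence completes the proof. ∎
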